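\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\fch}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Analyticity of the exercise boundaries of American options in a multidimensional pure jump L\'evy model}
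\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study American options on several assets in an exponential L\'evy model with no Gaussian component and with small jumps of order $\alpha\in[1,2)$. For a class of payoffs containing index, spread, max and multiple strike options, we prove that the value function is continuously differentiable and that the whole exercise boundary consists of hypersurfaces which are real analytic jointly in time and space. The result applies in every dimension to the normal inverse Gaussian and normal tempered stable models. It is false for every $\alpha<1$. The main tool is a boundary Harnack principle that is stable under complex perturbations of the equation.
\end{abstract}

\section{Introduction}
\label{sec1}

Consider $d\ge1$ assets whose logarithmic prices evolve, under a pricing measure $P$, according to
\begin{equation}
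\label{model}
X_t=x+\xi_t,\qquad Ee^{\xi^i_t}=e^{(r-\delta_i)t},\quad i=1,\dots,d .
\end{equation}
Here $\xi$ is a L\'evy process in $\BR^d$, $r\ge0$ is the interest rate and $\delta_i\ge0$ are the dividend yields. In this paper $\xi$ has no Gaussian component, and its L\'evy density is of order $|y|^{-d-\alpha}$ near the origin, with $1\le\alpha<2$. The case $\alpha=1$ includes the multivariate normal inverse Gaussian model.

Let $\ell_1,\dots,\ell_n$ be portfolios of cash and assets, and let $\psi=\max\{0,\ell_1,\dots,\ell_n\}$. If $t$ denotes the time left to maturity, the American option with payoff $\psi$ is worth
\begin{equation}
\label{value}
u(t,x)=\sup_{\sigma\le t}Ee^{-r\sigma}\psi(x+\xi_\sigma),
\end{equation}
where $\sigma$ runs over stopping times. This function solves the obstacle problem
\begin{equation}
\label{obst}
\min\{\partial_tu-Lu+ru,\ u-\psi\}=0,\qquad u(0,\cdot)=\psi,
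\end{equation}
where $L$ is the generator of $\xi$. The holder should take the portfolio $\ell_j$ on entering the set $\EE_j=\{(t,x):t>0,\ u(t,x)=\ell_j(x)\}$. Our subject is the regularity of the boundaries of these sets.

When $\xi$ has a nondegenerate Gaussian component, Klimsiak and Rozkosz (2018) proved that $u$ has Sobolev derivatives of second order, and they expressed the early exercise premium as an integral over the exercise region. They do not treat the boundary of that region, or models without diffusion. In the multidimensional Black--Scholes model, the shape of the exercise regions is described in Broadie and Detemple (1997) and Villeneuve (1999), and smoothness of their boundaries is proved for several payoffs in Laurence and Salsa (2009). For the put on one asset following a jump diffusion, see Yang, Jiang and Bian (2006) and Bayraktar and Xing (2009). For the put in a general one-dimensional L\'evy model, Lamberton and Mikou (2008, 2012) proved continuity of the critical price and studied smooth fit.

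Problem (\ref{obst}) has also been studied for stable operators and smooth obstacles, beginning with Caffarelli and Figalli (2013). Near the so-called regular points, the free boundary has a H\"older continuous normal. This is due to Barrios, Figalli and Ros-Oton (2018) for $\alpha>1$, and to Figalli, Ros-Oton and Serra (2023) for $\alpha=1$ and for more general symmetric homogeneous kernels. For $\alpha>1$, Kukuljan (2022) gained one more derivative in the parabolic scale. More is known in the stationary problem, where the regular part is smooth (Abatangelo and Ros-Oton (2020)) and, for the fractional Laplacian, analytic (Koch, R\"uland and Shi (2019)). These results say nothing about the remaining, degenerate points. We know of no published proof that the exercise boundary of a finite maturity option on several assets is differentiable in a tempered pure jump model.

Our main result, Theorem \ref{main}, says that under the hypotheses of Section \ref{sec2} the function $u$ is of class $C^1$ and, for suitable unit vectors $\ee_j$,
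\begin{equation}
\label{graph}
\EE_j=\{(t,\bar x+s\ee_j):t>0,\ \bar x\perp\ee_j,\ s\le b_j(t,\bar x)\},
\end{equation}
where \emph{each $b_j$ is real analytic jointly in $(t,\bar x)$}. In particular the boundary has no singular points. The theorem allows any number of assets, exercise regions with several components, and the critical order $\alpha=1$, at which the motion of the boundary is as strong as the jumps. Proposition \ref{sharp} shows that it fails for every $\alpha<1$. It does not cover the put on the minimum, or L\'evy measures carried by sets of lower dimension, such as those of independent assets.

The proof starts from the fact that the normal to $\partial\EE_j$ is the boundary value of a quotient of derivatives of $u-\ell_j$. We read this as a fixed point equation for the normal. We show that the equation still makes sense when the boundary is moved in complex directions, although the maximum principle is then lost, and that it is a holomorphic contraction on short time intervals. Analyticity follows because translates of the boundary solve an equation that depends holomorphically on the translation.

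Several ideas are borrowed. Applying the boundary Harnack principle to quotients of derivatives goes back to Athanasopoulos and Caffarelli (1985); for higher regularity in local problems see De Silva and Savin (2015) and Zhang (2023). Comparing solutions with mean exit times is modelled on Bogdan, Kulczycki and Kwa\'snicki (2008). A nonlocal parabolic boundary Harnack principle for symmetric kernels is proved in Figalli et al.\ (2023). Section \ref{sec3} uses probabilistic formulas for derivatives in the manner of De Angelis and Stabile (2019) and De Angelis and Peskir (2020). Introducing translations as parameters is the device of Angenent (1990) and Escher, Pr\"uss and Simonett (2003). Proposition \ref{ratio} is in the spirit of the theorem of Ruelle (1979) on products of positive operators.

\section{Exponential L\'evy model}
\label{sec2}

We treat cash as the asset number $0$, put $\delta_0=r$, and associate with $x\in\BR^d$ the price vector $S=(1,e^{x^1},\dots,e^{x^d})$. A portfolio $\ell_j=\sum_{i=0}^dw_{ji}S^i$ is regarded both as a function of $x$ and as a linear form in $S$. Let $I_j=\{i:w_{ji}>0\}$ be the set of its long positions. We assume:
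\begin{enumerate}
\item[(P)] The sets $I_1,\dots,I_n$ are pairwise disjoint, nonempty, proper subsets of $\{0,\dots,d\}$, and $\delta_i>0$ for $i\in\bigcup_jI_j$. Moreover, $\ell_j(S)<\psi(S)$ for every nonzero $S\in[0,\infty)^{d+1}$ such that $S^i=0$ for all $i\in I_j$.
\end{enumerate}
Let $e_1,\dots,e_d$ be the standard basis. Let $\ee_j$ be the unit vector in the direction of $\sum_{i\notin I_j}e_i$ if $0\in I_j$, and of $-\sum_{i\in I_j}e_i$ otherwise. Put
\[
A_j=\sum_{i\in I_j}w_{ji}S^i,\qquad B_j=\sum_{i\notin I_j}S^i,\qquad N=\sum_{i=0}^dS^i .
\]
The function $\log(B_j/A_j)$ has bounded derivatives and increases at a constant rate along $\ee_j$. With $y^\vee=\max\{0,y^1,\dots,y^d\}$ we have $N(x+y)\le e^{y^\vee}N(x)$, and the same holds for $A_j$.

The generator of $\xi$ is
\[
L\phi(x)=\gamma\cdot\nabla_x\phi(x)+\int\big(\phi(x+y)-\phi(x)-\fch_{\{|y|\le1\}}\,y\cdot\nabla_x\phi(x)\big)k(y)\,dy,
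\]
where $\gamma$ is determined by (\ref{model}). We assume that $1\le\alpha<2$ and that the following hold for some $c_0\in(0,1)$ and $C_0>0$, where $\bar k(y)=|y|^{-d-\alpha}e^{-(1+c_0)y^\vee}$.
\begin{enumerate}
\item[(H1)] $k\le C_0\bar k$.
\item[(H2)] For all $R>0$ and $j$, the function $|y|^{d+\alpha}k(y)$ is bounded away from zero on the set $\{0<|y|\le R,\ |y/|y|-\ee_j|<c_0\}$.
\item[(H3)] If $\alpha=1$, then $\sup_{\rho\le1}|\int_{\rho<|y|\le1}y\,k(y)\,dy|<\infty$.
\item[(H4)] Unless $d=n=1$, $k$ extends holomorphically to the points $y+\zeta$ with $y\in\BR^d$, $\zeta\in\BC^d$, $|\zeta|<c_0|y|$, and at these points
\[
|k(y+\zeta)|\le C_0\bar k(y),\qquad |k(y+\zeta)-k(-y-\zeta)|\le C_0|y|^{1-d-\alpha}.
\]
\end{enumerate}
Examples are given in Section \ref{sec6}.

Throughout, time is confined to an arbitrary compact interval $\II\subset(0,\infty)$. As $\II$ is arbitrary, a statement already proved may be used on a slightly larger interval. Positive constants $c,C$ may depend on $\II$, the model and the payoff, but not on the position in space or on the scale $\rho\in(0,1]$. We write $z=(t,x)$, denote by $\nabla$ the gradient in $z$, and identify $y\in\BR^d$ with $(0,y)$. The open ball is $\BB(x,\rho)$. Dot products of complex vectors are bilinear.

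For $\rho\le1$, write $\xi=\xi'+\xi''$ and $L=L'+L''$, where the compound Poisson process $\xi''$ collects the jumps longer than $\rho$. By (H1) and (H3), $|E\xi'_t|\le Ct\rho^{1-\alpha}$ and the variance of $\xi'_t$ is at most $Ct\rho^{2-\alpha}$. Taylor's and Dynkin's formulas give
\begin{equation}
\label{basic}
|L\phi|\le C\sum_{l=0}^2\rho^{l-\alpha}\|\nabla_x^l\phi\|_\infty,\qquad
P\Big(\sup_{s\le t}|\xi_s|\ge\rho\Big)\le Ct\rho^{-\alpha}.
\end{equation}
If $\phi$ and its derivatives up to order two are bounded by $N$, then $|L\phi|\le CN$, and likewise with $A_j$ in place of $N$. By (H1) and Doob's inequality, $E\sup_{s\le t}N(x+\xi_s)\le CN(x)$. By (\ref{basic}) and (H2), the characteristic exponent $\Psi$ of $\xi$ satisfies
\begin{equation}
\label{symbol}
|\Psi(\zeta)|\le C(1+|\zeta|^\alpha),\qquad \operatorname{Re}\Psi(\zeta)\ge c|\zeta|^\alpha-C,\qquad\zeta\in\BR^d .
\end{equation}

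\begin{lemma}
\label{levy}
\begin{enumerate}[\rm(i)]
\item If $t/\rho^\alpha$ stays in a compact subset of $(0,\infty)$, then $\xi'_t/\rho$ has a density which, together with its derivatives up to order two, is bounded by $Ce^{-2|y|}$.
\item If $\phi$ is Borel and $|\phi|\le N$, then $E\phi(x+\xi_t)$ is locally Lipschitz on $(0,\infty)\times\BR^d$, with gradient bounded by $CN(x)$.
\item There is $M_1$ such that $\inf_{\rho\le1}P(|\xi_{\rho^\alpha}+a\rho\,\ee_j|\le M_1\rho)>0$ for all $a>0$ and $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The characteristic function of $\xi'_t/\rho$ is entire. By (H1)--(H3) it is bounded by $C\exp(-c|\operatorname{Re}\zeta|^\alpha)$ for $|\operatorname{Im}\zeta|\le2$. Shifting the contour in the inversion formula gives (i).

By (i) with $\rho=1$, the spatial derivatives of $E\phi(x+\xi_t)$ up to order two are bounded by $CN$. Dynkin's formula then gives the bound in time, which proves (ii).

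For (iii), write $\xi'=\xi^\circ+(\xi^1-E\xi^1)$ with independent terms, where $\xi^1$ is compound Poisson with L\'evy density $c|y|^{-d-\alpha}$ on the part of the cone in (H2) where $\eta\rho<|y|\le\rho$. Then $E\xi^1_{\rho^\alpha}=c'\rho\,\ee_j\int_\eta^1s^{-\alpha}ds$. Since $\alpha\ge1$, we can choose $\eta$, independently of $\rho$, so that this equals $a\rho\,\ee_j$. The probability that $\xi^1$ and $\xi''$ do not jump before time $\rho^\alpha$ is bounded below. Finally, $E|\xi^\circ_{\rho^\alpha}|^2\le C\rho^2$ with $C$ independent of $\eta$.
\end{proof}

\section{Optimal stopping problem and exercise regions}
\label{sec3}

\begin{lemma}
\label{regions}
\begin{enumerate}[\rm(i)]
\item $u$ is continuous, it is locally Lipschitz for $t>0$, and $|\nabla u|\le CN$ a.e.
\item $u>0$ for $t>0$. If $B_j\le cA_j$, then $u=\ell_j$. If $B_j\ge CA_j$, then $u-\ell_j\ge cN$.
\item $\ell_j-\ell_i\ge cN$ on $\EE_j$ for $i\ne j$.
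\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bound in $x$ follows from $|\nabla_x\psi|\le CN$. Let $u^E(t,x)=Ee^{-rt}\psi(X_t)$. For a stopping time $\sigma\le t+s$,
\[
e^{-r\sigma}\psi(X_\sigma)=e^{-r(\sigma\wedge t)}\psi(X_{\sigma\wedge t})+e^{-r(\sigma\vee t)}\psi(X_{\sigma\vee t})-e^{-rt}\psi(X_t).
\]
As $\psi$ is a maximum of portfolios, (\ref{model}) and Jensen's inequality show that the middle term has expectation at most $u^E(t+s,x)+CsN(x)$. Hence
\[
0\le u(t+s,x)-u(t,x)\le u^E(t+s,x)-u^E(t,x)+CsN(x),
\]
and Lemma \ref{levy}(ii) applies.

(ii) The last assertion holds with $\psi$ in place of $u$, by (P), homogeneity and compactness. Since the sets $I_j$ are disjoint, $\psi=\ell_j>0$ when $B_j/A_j$ is small. Lemma \ref{levy}(iii) with large $a$ therefore gives $u>0$.

Write $\ell_j=A_j-B'$, where $0\le B'\le CB_j$, and choose $C_1$ so that $\psi\le A_j+C_1B_j$. Take a smooth $\zeta:\BR\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
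\[
W=A_j+C_1B_j-\zeta\big(B_j/(\eta A_j)\big)(B'+C_1B_j).
\]
For small $\eta$ we have $W\ge\psi$, and $W=\ell_j$ on $\{B_j\le\eta A_j\}$. The last term of $W$ and its derivatives up to order two are bounded by $C\eta A_j$. Since $(L-r)S^i=-\delta_iS^i$,
\[
(L-r)W\le\Big(C\eta-\min_{i\in I_j}\delta_i\Big)A_j\le0
\]
for small $\eta$. Thus $u\le W$.

(iii) Let $(t,x)\in\EE_j$, so that $A_j\ge cN$ by (ii). Put $\Xi=\ell_i-\ell_j$, and suppose that $\Xi(x)\ge-\rho N(x)$ with $\rho$ small. Depending on whether $0\in I_j$ or not, $\partial_{\ee_j}\Xi$ is a positive multiple of $\Xi(S)-\Xi(S\fch_{I_j})$ or of $-\Xi(S\fch_{I_j})$. As $-\Xi(S\fch_{I_j})\ge A_j$, we get $\partial_{\ee_j}\Xi(x)\ge cN(x)$.

Let $s=\rho^\alpha\le t$. Consider the event that $|\xi'_s|\le C\rho$ and that $\xi''$ makes exactly one jump $y$ before time $s$, lying in a narrow cone around $\ee_j$, with $C'\rho\le|y|\le c$. On this event $\Xi(X_s)\ge c|y|N(x)$. Therefore
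\[
\ell_j(x)=u(t,x)\ge Ee^{-rs}(\ell_j+\Xi^+)(X_s)\ge\ell_j(x)+sN(x)\Big(c\int_{C'\rho}^c\vartheta^{-\alpha}\,d\vartheta-C\Big).
\]
Since $\alpha\ge1$, this is impossible if $\rho$ is below some positive constant.
\end{proof}

Thus the exercise region $\EE=\{t>0,\ u=\psi\}$ is the disjoint union of the sets $\EE_j$. Its complement in $(0,\infty)\times\BR^d$ is denoted by $\CC$. By (iii) we can fix smooth functions $\chi_j:\BR^d\to[0,1]$, with bounded derivatives and disjoint supports, such that $\chi_j=1$ within a fixed distance of the sections of $\EE_j$. If $n=1$ we take $\chi_1\equiv1$. Put
\[
v_j=e^{rt}(u-\ell_j),\qquad H_j=\nabla(e^{rt}\ell_j),\qquad f_j=(L-\partial_t)(e^{rt}\ell_j)=-e^{rt}\sum_i\delta_iw_{ji}S^i .
\]
Then $v_j\ge0$ and $\partial_{\ee_j}f_j\ge0$.

The function $u$ is convex in $S$. Hence $s\mapsto v_j(t,x+s\ee_j)$ is a convex function of $e^{as}$ for some $a$ with $0<|a|\le1$. By Lemma \ref{regions}(ii), it vanishes for $s$ near $-\infty$ and is positive for $s$ near $+\infty$. So it is nondecreasing, and so is its derivative multiplied by $e^s$. This gives (\ref{graph}) with a finite function $b_j$. Define the height and the free boundary by
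\[
h_j(t,\bar x+s\ee_j)=s-b_j(t,\bar x),\qquad\Gamma_j=\{h_j=0\}.
\]
If $p_j(z)$ lies between the two one-sided derivatives of $v_j$ along $\ee_j$, then
\begin{equation}
\label{convex}
0\le p_j(z)\le e^\rho\rho^{-1}v_j(z+\rho\ee_j),\qquad v_j\le h_je^{h_j}p_j\quad\text{on }\{h_j>0\}.
\end{equation}

Under $P_z$, $z=(t,x)$, let $Z_s=(t-s,x+\xi_s)$, and let $\tau$ be the exit time of $Z$ from $\CC$. Put $U=e^{rt}u$. By the general theory of optimal stopping (Peskir and Shiryaev (2006, section 2)), $U(Z_s)$ is a supermartingale and $U(Z_{s\wedge\tau})$ is a martingale.

For $z_0=(t_0,x_0)$, let $Q_\rho=Q_\rho(z_0)=(t_0-\rho^\alpha,t_0]\times\BB(x_0,\rho)$. Let $\sigma_\rho$ be the exit time of $Z$ from $Q_\rho\cap\CC$, and let $m_\rho(z)=\rho^{-\alpha}E_z\sigma_\rho$.

\begin{definition}
A Borel function $\Phi$ is a \emph{solution in $Q_\rho$ with source $F$} if it vanishes on $Q_\rho\setminus\CC$ and
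\[
\Phi(z)=E_z\Big(\Phi(Z_\sigma)+\int_0^\sigma F(Z_s)\,ds\Big)
\]
for all $z\in Q_\rho$ and all stopping times $\sigma\le\sigma_\rho$.
\end{definition}

The influence of the source and of distant values is measured by
\[
T_\rho(\Phi,F)=\rho^\alpha\sup_{(t,x)\in Q_\rho}\Big(|F(t,x)|+\int_{|y-x_0|\ge2\rho}|\Phi(t,y)|\,k(y-x)\,dy\Big).
\]
We use repeatedly the compensation formula: a jump from $X_{s-}$ into $dy$ occurs at the rate $k(y-X_{s-})\,dy$.

\begin{lemma}
\label{upper}
If $\Phi$ is a solution in $Q_\rho$ with source $F$, then
\[
|\Phi|\le Cm_\rho\Big(\sup_{Q_{2\rho}}|\Phi|+T_\rho(\Phi,F)\Big)\quad\text{on }Q_{\rho/2}.
\]
\end{lemma}

\begin{proof}
Take a smooth $\zeta\ge0$ that vanishes on $Q_{\rho/2}$, equals $1$ outside $Q_\rho$ for $t\le t_0$, and satisfies $|(L-\partial_t)\zeta|\le C\rho^{-\alpha}$; see (\ref{basic}). Dynkin's formula gives $P_z(Z_{\sigma_\rho}\notin Q_\rho)\le Cm_\rho(z)$. This controls the exits into $Q_{2\rho}\setminus Q_\rho$. Exits into $Q_\rho\setminus\CC$ contribute nothing. The remaining exits and the source contribute at most $m_\rho T_\rho(\Phi,F)$.
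\end{proof}

\begin{theorem}
\label{lip}
The function $u$ is of class $C^1$ on $(0,\infty)\times\BR^d$, and $b_j$ is Lipschitz on $\II\times\ee_j^\perp$. Starting from any point of $\EE$, the process $Z$ enters the interior of $\EE$ immediately. Moreover, $\nabla v_j$ is a solution with source $\nabla f_j$ in every cylinder that meets no $\EE_i$ with $i\neq j$. There are $\Lambda,\rho_1>0$ such that $p_j=\partial_{\ee_j}v_j$ satisfies
\begin{equation}
\label{cone}
|\nabla v_j|\le\Lambda p_j\quad\text{within distance $\rho_1$ of }\EE_j .
\end{equation}
\end{theorem}

\begin{proof}
Choose $s_0>0$ below $\II$ such that $U$ is differentiable at almost every point of $\{s_0\}\times\BR^d$. For $z=(t,x)$ with $s=t-s_0>0$, and for small $\zeta\in\BR^{1+d}$,
\[
U(z+\zeta)\ge E_z\Big(\sum_j(e^{rt}\ell_j)(Z_\tau+\zeta)\fch_{\{\tau\le s,\,Z_\tau\in\EE_j\}}+U(Z_s+\zeta)\fch_{\{\tau>s\}}\Big),
\]
with equality for $\zeta=0$. Since $\xi_s$ has a density, the right-hand side is differentiable at $\zeta=0$, with gradient
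\[
G(z)=E_z\Big(\sum_jH_j(Z_\tau)\fch_{\{\tau\le s,\,Z_\tau\in\EE_j\}}+\nabla U(Z_s)\fch_{\{\tau>s\}}\Big).
\]
So $G(z)$ is a subgradient of $U$ at every $z$, and $G=\nabla U$ a.e. Also $|G|\le CN$, $G=H_j$ on $\EE_j$, and $G(Z_{\cdot\wedge\tau})$ is a martingale. Consequently $g_j=G-H_j$ is a solution with source $\nabla f_j$ in the cylinders described in the theorem, and $p_j=g_j\cdot\ee_j$ satisfies (\ref{convex}).

Let $z_*\in\CC$, and take $t'<t_*$ close to $t_*$. For $z$ near $z_*$, the probability $P_z(\tau\le t-t')$ is uniformly small. Hence $G(z)$ is uniformly close to $EG(t',x+\xi_{t-t'})$, which is continuous by Lemma \ref{levy}(ii). Thus $G$ is continuous on $\CC$.

Let $\rho_1$ be small, and let $z\in\overline{\CC}$ be within distance $\rho_1$ of $\EE_j$. Then $B_j/A_j$ is bounded above and below at $x$. By Lemma \ref{regions}(ii) and (\ref{convex}), for a large constant $M_0$,
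\begin{equation}
\label{far}
p_j\ge cN(x)\quad\text{on }\II\times\BB(x+M_0\ee_j,1).
\end{equation}
Let $\sigma$ be the exit time from $Q_{\rho_1}(z)\cap\CC$. We have $p_j\ge0$ and $\partial_{\ee_j}f_j\ge0$, and by (H2) jumps into the ball in (\ref{far}) occur before $\sigma$ at a rate at least $c$. Together with Lemma \ref{upper}, this gives
\begin{equation}
\label{twos}
p_j(z)\ge cN(x)E_z\sigma,\qquad|g_j(z)|\le CN(x)E_z\sigma .
\end{equation}
Hence $|g_j|\le\Lambda p_j$ near $\EE_j$, and there $v_j$ is nondecreasing in all directions $\ee_j+\zeta$ with $|\zeta|\le1/\Lambda$. So $\EE_j$ contains a truncated cone of fixed size with vertex at each of its points, and $b_j$ is Lipschitz.

By Lemma \ref{levy}(iii) with large $a$, and since $\rho^\alpha\le\rho$, the process started at the vertex is in the interior of this cone at time $\rho^\alpha$ with probability bounded below. By Blumenthal's zero--one law it enters the interior immediately. Entering an open set is stable under small translations of the path, so $E_z(\tau\wedge1)\to0$ as $z$ tends to a point of $\Gamma_j$. By (\ref{twos}), $g_j(z)\to0$. Thus $G$ is continuous everywhere, $U\in C^1$ and $g_j=\nabla v_j$.
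\end{proof}

\section{Cauchy--Dirichlet problem}
\label{sec4}

In this section we fix $j$ and $z_0=(t_0,x_0)\in\Gamma_j$, and we omit the index $j$ from $\ee,v,p,f,h$. Constants do not depend on $z_0$. All previous estimates are unchanged if $u,\psi$, the portfolios and $N$ are divided by $N(x_0)$, so we assume that $N(x_0)=1$.

We choose a large constant $M$, as required below, and then $\rho_0$ so small that (\ref{cone}) holds and $\chi_j=1$ on the closure of $Q_{8M\rho_0}$. For $\rho\le\rho_0$ put
\[
\pi(\rho)=\sup_{Q_\rho}p,\qquad D_\rho=\BB(x_0+2M\rho\ee,\rho),\qquad K_\rho=(t_0-3\rho^\alpha,t_0-2\rho^\alpha)\times D_\rho .
\]

\subsection{Boundary Harnack principle}

Let $z\in Q_\rho$ and $z'\in[t_0-3\rho^\alpha,t_0]\times D_\rho$. For large $M$, (\ref{cone}) gives $v(z')\ge v(z+\rho\ee)$. Since $h(z')\le C\rho$, it follows from (\ref{convex}) that
\begin{equation}
\label{carleson}
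p\ge c\,\pi(\rho)\quad\text{on }[t_0-3\rho^\alpha,t_0]\times D_\rho .
\end{equation}

\begin{lemma}
\label{lower}
Let $\rho\le\rho_0$. If $\Phi$ is a solution in $Q_{3M\rho}$ with source $F$, and $\Phi\ge0$ on $Q_{6M\rho}$, then
\[
\Phi\ge m_\rho\big(c\avg_{K_\rho}\Phi-C\,T_{3M\rho}(\Phi^-,F^-)\big)\quad\text{on }Q_{\rho/2}.
\]
\end{lemma}

\begin{proof}
Let $x_1=x_0+M\rho\ee$ and $\Omega_1=\{X_{\sigma_\rho}\in\BB(x_1,\rho)\}$. By (H1) and (H2), $P_z(\Omega_1)$ is comparable to $m_\rho(z)$. Outside $\Omega_1$ put $\sigma=\sigma_\rho$. On $\Omega_1$ let $\sigma$ be the first time after $\sigma_\rho$ at which $Z$ leaves $(t_0-3\rho^\alpha,t_0]\times\BB(x_1,M_2\rho)$. By (\ref{basic}) we can fix $M_2$, independently of $M$, so that with conditional probability at least $1/2$ this happens only at the time level $t_0-3\rho^\alpha$.

If $M$ is large compared with $M_2$, this cylinder lies in $\CC\cap Q_{3M\rho}$, and jumps from it into $D_\rho$ lie in the cone of (H2). Hence
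\[
E_z\big(\Phi(Z_\sigma);Z_\sigma\in K_\rho\big)\ge cm_\rho(z)\avg_{K_\rho}\Phi,\qquad E_z\sigma\le C\rho^\alpha m_\rho(z).
\]
The only negative contributions to $\Phi(z)$ come from $F^-$ and from jumps out of $\BB(x_0,6M\rho)$. By the bound on $E_z\sigma$, they amount to at most $Cm_\rho(z)T_{3M\rho}(\Phi^-,F^-)$.
\end{proof}

\begin{lemma}
\label{growth}
There is $\alpha_1\in[\alpha/2,\alpha)$ such that, for $\rho\le R\le\rho_0$,
\begin{equation}
\label{gr}
\pi(R)\le C(R/\rho)^{\alpha_1}\pi(\rho),\qquad\pi(\rho)\ge c\rho^{\alpha_1}.
\end{equation}
\end{lemma}

\begin{proof}
Start $Z$ at $z=z_0+\rho\ee/2$, and stop it on leaving $Q_{c\rho}(z)\subset\CC$. By (\ref{basic}), the mean exit time is at least $c\rho^\alpha$. The balls $D_{2^l\rho}$ are disjoint, and jumps into $D_R$ occur at a rate at least $cR^{-\alpha}$. So (\ref{carleson}) gives
\[
\rho^{-\alpha}\pi(\rho)\ge c\,\Sigma(\rho),\qquad\text{where}\quad\Sigma(\rho)=\sum_{l\ge0,\ 2^l\rho\le\rho_0}(2^l\rho)^{-\alpha}\pi(2^l\rho).
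\]
Thus $\Sigma(2\rho)=\Sigma(\rho)-\rho^{-\alpha}\pi(\rho)\le(1-c)\Sigma(\rho)$. Iterating, and using the monotonicity of $\pi$, we get the first inequality. The same argument with (\ref{far}) gives $\pi(\rho_0)\ge c$, whence the second.
\end{proof}

Combining (\ref{gr}) with $p\le CN$, we obtain
\begin{equation}
\label{pbound}
p(t,x)\le C\pi(\rho)\big(1+|x-x_0|/\rho\big)^{\alpha_1}N(x),\qquad t_0-(2\rho)^\alpha\le t\le t_0,\quad x\in\BR^d .
\end{equation}
Since $k(y-x)\le C|y-x|^{-d-\alpha}N(x)/N(y)$ and $\alpha_1<\alpha$, this implies $T_\rho(p,\partial_\ee f)\le C\pi(\rho)$. Lemmas \ref{upper} and \ref{lower} and (\ref{carleson}) now yield
\begin{equation}
\label{pm}
c\,m_\rho\pi(\rho)\le p\le Cm_\rho\pi(\rho)\quad\text{on }Q_{\rho/2}.
\end{equation}

\begin{proposition}
\label{bhp}
There is $\eps\in(0,(\alpha-\alpha_1)/3]$ with the following property. Let $\rho\le\rho_0$, and let $\Phi$ be a solution in $Q_\rho$ with source $F$ such that $\sup_{Q_{2\rho}}|\Phi|+T_\rho(\Phi,F)\le\pi(\rho)$. Then there is a number $\lambda$, $|\lambda|\le C$, such that
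\[
|\Phi-\lambda p|\le C(R/\rho)^\eps p\quad\text{on }Q_R,\qquad R\le\rho/2 .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{upper} and (\ref{pm}), $|\Phi|\le C_1p$ on $Q_{\rho/2}$. Let $R_l=(12M)^{-l}\rho/2$ and $o_l=2C_1\vartheta^{l-l_0}$, with $\vartheta<1$ and $l_0$ to be chosen. We construct nested intervals $[a_l,a_l+o_l]$ containing the values of $\Phi/p$ on $Q_{R_l}\cap\CC$. For $l\le l_0$, take the intervals centred at $0$.

Suppose that they are constructed up to some $l\ge l_0$, and let $R=R_l/(6M)$. The functions $\Phi-a_lp$ and $(a_l+o_l)p-\Phi$ add up to $o_lp$. By (\ref{carleson}), one of them, say $W$, satisfies $\avg_{K_R}W\ge c\,o_l\pi(R)$. Denote its source by $F_W$. We have $W\ge0$ on $Q_{R_l}$, and $W\ge-(o_i-o_l)p$ on $Q_{R_i}$ for $i<l$. Splitting the integral in $T_{3MR}$ into annuli, and using (\ref{gr}) and (\ref{pbound}), we get
\begin{align*}
T_{3MR}(W^-,F_W^-)&\le CR^\alpha\Big(\sum_{i<l}(o_i-o_l)R_i^{-\alpha}\pi(R_i)+\rho^{-\alpha}\pi(\rho)\Big)\\
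&\le C\,o_l\pi(R)\Big(\sum_{i\ge1}(\vartheta^{-i}-1)q^i+\vartheta^{l_0-l}q^l\Big),
\end{align*}
where $q=(12M)^{\alpha_1-\alpha}<1$. The last bracket is arbitrarily small if $\vartheta\in(q,1)$ is close to $1$ and $l_0$ is large. Then Lemma \ref{lower} and (\ref{pm}) give $W\ge c'o_lp$ on $Q_{R/2}=Q_{R_{l+1}}$, with $c'$ independent of $\vartheta$ and $l_0$. Taking also $\vartheta\ge1-c'$ completes the induction. Let $\lambda$ be the common point of the intervals.
\end{proof}

\begin{corollary}
\label{stefan}
The gradient $\nabla h$ is bounded and uniformly H\"older continuous on $\II\times\BR^d$, and
\begin{equation}
\label{st}
|\nabla v-\nabla h(z_0)\,p|\le CR^\eps p\quad\text{on }Q_R,\qquad R\le\rho_0/2 .
\end{equation}
\end{corollary}

\begin{proof}
Proposition \ref{bhp} with $\rho=\rho_0$ gives (\ref{st}) with some vector $\lambda(z_0)$ in place of $\nabla h(z_0)$. Let $z_0'\in\Gamma_j$ be close to $z_0$, with $t_0'\le t_0$. Small cylinders at $z_0'$ lie in $Q_R(z_0)$ for $R=2|z_0-z_0'|^{1/\alpha}$. So $|\lambda(z_0)-\lambda(z_0')|\le C|z_0-z_0'|^{\eps/\alpha}$.

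For small $\eta$, the level sets $\{v=\eta\}$ are locally $C^1$ graphs in the direction $\ee$, and they converge to $\Gamma_j$ as $\eta\to0$. Their height functions have gradient $\nabla v/p$, evaluated on the level set. These gradients are bounded and converge pointwise to $\lambda$. Hence $\nabla h=\lambda$ on $\Gamma_j$, and $\nabla h$ is constant along $\ee$.
\end{proof}

\subsection{Weighted estimates and variational solutions}

We now restate Proposition \ref{bhp} in norms that are stable under complex perturbations. Put $\alpha_2=\alpha_1+2\eps<\alpha$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. For $\rho\le1$ let
\[
\omega_\rho(x)=\rho^{-d/2}\Big\langle\frac{x-x_0}{\rho}\Big\rangle^{-d/2-\alpha_2}\frac1{N(x)},\qquad\|\phi\|_\rho=\|\omega_\rho\phi\|_{L^2}.
\]
On $H^{\alpha/2}(\BR^d)$ we use the norm given by
\[
|\phi|_{\rho,+}^2=\iint\frac{|\phi(x)-\phi(y)|^2}{|x-y|^{d+\alpha}}\,dx\,dy+\rho^{-\alpha}\|\phi\|_{L^2}^2,
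\]
and $|\cdot|_{\rho,-}$ is the dual norm. Let $\|\phi\|_{\rho,\pm}=|\omega_\rho\phi|_{\rho,\pm}$. The spaces $\HH$ and $\HH^\pm$ defined by $\|\cdot\|_\rho$ and $\|\cdot\|_{\rho,\pm}$ do not depend, as sets, on $\rho$ or $x_0$. Note that $\|N\|_\rho\le C$ and $\|\phi\|_{\rho,-}\le\rho^{\alpha/2}\|\phi\|_\rho$.

Long jumps act boundedly in these norms:
\begin{equation}
\label{long}
\Big\|\int_{|y|>\rho}|\phi(\cdot+y)|\,\bar k(y)\,dy\Big\|_\rho\le C\rho^{-\alpha}\|\phi\|_\rho .
\end{equation}
Indeed, the exponential factor in $\bar k$ absorbs $N(x+y)/N(x)$. After rescaling, with $a=d/2+\alpha_2$, it remains to bound on $L^2$ the kernel
\[
\langle x\rangle^{-a}\langle x'\rangle^a\langle x-x'\rangle^{-d-\alpha}\le C\langle x-x'\rangle^{-d-\alpha}+C\langle x\rangle^{-a}\langle x-x'\rangle^{a-d-\alpha}.
\]
The first term is an integrable convolution kernel. The second is a Hilbert--Schmidt kernel, because $0<\alpha_2<\alpha$.

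For $\phi\in\HH$, a Borel function $F$ with $|F|\le CN$, and $t\ge s$, consider
\begin{equation}
\label{prob}
\Phi(t,x)=E_{t,x}\Big(\phi(X_{t-s})\fch_{\{\tau>t-s\}}+\int_0^{\tau\wedge(t-s)}F(Z_\vartheta)\,d\vartheta\Big).
\end{equation}
By Theorem \ref{lip}, the vector function
\[
g=\nabla U-\sum_i\chi_iH_i
\]
vanishes on $\EE$ and is of this form, with $\phi=g(s)$ and $F=(L-\partial_t)\sum_i\chi_iH_i$. Near $z_0$ it equals $\nabla v$. Apply (\ref{st}) and (\ref{pbound}) near $x_0$, and use $|g|+p\le CN$ and (\ref{gr}) elsewhere. Since $\alpha_1+\eps<\alpha_2$, we obtain
\begin{equation}
\label{gp}
\|p(t)\|_\rho\le C\pi(\rho),\qquad\|g(t)-\nabla h(z_0)p(t)\|_\rho\le C\rho^\eps\pi(\rho),\qquad t=t_0-\rho^\alpha .
\end{equation}

\begin{proposition}
\label{step}
Let $\rho\le\rho_0$. There is a linear functional $\lambda$ on $\HH$ such that $|\lambda(\phi)|\le C\|\phi\|_\rho/\pi(\rho)$ and the following holds. If $\Phi$ is given by \mbox{\rm(\ref{prob})} with $s=t_0-\rho^\alpha$ and $F=0$, then for every $\kappa\le1/16$,
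\[
\frac{\|\Phi(t)-\lambda(\phi)p(t)\|_{\kappa\rho}}{\pi(\kappa\rho)}\le C\kappa^\eps\,\frac{\|\phi\|_\rho}{\pi(\rho)},\qquad t=t_0-(\kappa\rho)^\alpha .
\]
\end{proposition}

\begin{proof}
We may assume that $\phi$ is real and $\|\phi\|_\rho=\pi(\rho)$. We have $|\Phi(t,x)|\le E|\phi|(x+\xi'_{t-s}+\xi''_{t-s})$. By (\ref{long}), averaging over $\xi''_{t-s}$ is a bounded operation in $\|\cdot\|_\rho$. By Lemma \ref{levy}(i) and the inequalities of Young and Cauchy--Schwarz,
\[
\|\Phi(t)\|_\rho+\sup_{\BB(x_0,\rho)}|\Phi(t)|\le C\pi(\rho),\qquad t_0-\rho^\alpha/2\le t\le t_0 .
\]
As $\alpha_2<\alpha$, the Cauchy--Schwarz inequality also gives $T_{\rho/4}(\Phi,0)\le C\pi(\rho)$. Apply Proposition \ref{bhp} at the scale $\rho/4$. The number $\lambda(\phi)$, being a limit of $\Phi/p$, is linear in $\phi$.

Let $t=t_0-(\kappa\rho)^\alpha$. For $|x-x_0|<\rho/16$, Proposition \ref{bhp} and (\ref{pbound}) give
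\[
|\Phi-\lambda p|(t,x)\le C\kappa^\eps\pi(\kappa\rho)\big(1+|x-x_0|/(\kappa\rho)\big)^{\alpha_1+\eps},
\]
so this region contributes at most $C\kappa^\eps\pi(\kappa\rho)$ to the norm. Outside it, $\omega_{\kappa\rho}\le C\kappa^{\alpha_2}\omega_\rho$. The contribution from there is at most $C\kappa^{\alpha_2}\pi(\rho)\le C\kappa^{2\eps}\pi(\kappa\rho)$, by (\ref{gr}).
\end{proof}

\begin{definition}
Let $\phi\in\HH$ vanish outside the section of $\CC$ at time $s$, and let $F\in L^2(s,s';\HH^-)$. A function $\Phi\in L^2(s,s';\HH^+)$ is a \emph{variational solution} with data $\phi$ and source $F$ if it vanishes a.e.\ outside $\CC$ and
\[
\int_s^{s'}\big(\langle\Phi,\partial_t\zeta\rangle+\langle L\Phi+F,\zeta\rangle\big)\,dt+\langle\phi,\zeta(s)\rangle=0
\]
for all $\zeta\in C_c^\infty(\CC\cap\{t<s'\})$.
\end{definition}

\begin{proposition}
\label{var}
Let $s'-s\le\rho^\alpha\le1$. The operator $L$ is bounded from $\|\cdot\|_{\rho,+}$ to $\|\cdot\|_{\rho,-}$, uniformly in $\rho$. There is a unique variational solution. It is weakly continuous with values in $\HH$, and
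\begin{equation}
\label{energy}
\sup_t\|\Phi(t)\|_\rho^2+\int_s^{s'}\|\Phi\|_{\rho,+}^2\,dt\le C\Big(\|\phi\|_\rho^2+\int_s^{s'}\|F\|_{\rho,-}^2\,dt\Big).
\end{equation}
If $|F|\le CN$, then $\Phi(t)$ is given by \mbox{\rm(\ref{prob})} for every $t$.
\end{proposition}

\begin{proof}
Write $\omega=\omega_\rho$ and $\hat L=\omega L\omega^{-1}$. We have
\[
\omega L'(\omega^{-1}\phi)-L'\phi=\phi\,\omega L'\omega^{-1}+\int_{|y|\le\rho}(\phi(\cdot+y)-\phi)\Big(\frac{\omega}{\omega(\cdot+y)}-1\Big)k(y)\,dy .
\]
Here $|\omega L'\omega^{-1}|\le C\rho^{-\alpha}$, and the last bracket is $O(|y|/\rho)$. Together with (\ref{long}), this gives $\|(\hat L-L)\phi\|_{L^2}\le C\rho^{-\alpha/2}|\phi|_{\rho,+}$. So by (\ref{symbol}), $\hat L$ is bounded from $|\cdot|_{\rho,+}$ to $|\cdot|_{\rho,-}$, and
\begin{equation}
\label{garding}
-\operatorname{Re}\langle\hat L\phi,\bar\phi\rangle\ge c|\phi|_{\rho,+}^2-C\rho^{-\alpha}\|\phi\|_{L^2}^2 .
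\end{equation}

A parabolic problem given by a bounded form satisfying (\ref{garding}) is well posed and obeys the energy identity (Lions and Magenes (1972, chapter 3)). Hence, for $\nu>0$, the problem
\[
\partial_t\Phi_\nu=L\Phi_\nu-\nu\fch_{\EE}\Phi_\nu+F,\qquad\Phi_\nu(s)=\phi,
\]
has a solution in the whole space. It satisfies (\ref{energy}) uniformly in $\nu$, even with $\nu\int_\EE|\omega\Phi_\nu|^2$ added on the left. A weak limit $\Phi$ as $\nu\to\infty$ is a variational solution. When tested against a function supported in $\CC$, the functions $\Phi_\nu(t)$ are equicontinuous in $t$. This gives convergence in $\CC$ at each time, weak continuity and (\ref{energy}).

If $|F|\le CN$, then $\Phi_\nu$ is given by the Feynman--Kac formula with killing rate $\nu\fch_\EE$. By Theorem \ref{lip}, $Z$ spends positive time in $\EE$ immediately after $\tau$. So this formula converges to (\ref{prob}).

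For uniqueness, let $\phi=0$ and $F=0$, and put $W=\omega\Phi$ and $\delta=\min\{1,h_1,\dots,h_n\}$. If $(t,x)\in\CC$ and $\delta(t,x)<1$, then $W(t)$ vanishes on a ball of radius $c\delta$ at distance at most $2\delta$ from $x$. This gives Hardy's inequality
\[
\int\delta^{-\alpha}|W(t)|^2\,dx\le C|W(t)|_{\rho,+}^2 .
\]
Let $\zeta_\eta=\min\{1,(\delta/\eta-1)^+\}$. The function $\zeta_\eta W$ satisfies $\partial_t(\zeta_\eta W)=\zeta_\eta\hat LW+W\partial_t\zeta_\eta$ in the whole space, so
\[
\frac12\|\zeta_\eta W(t)\|_{L^2}^2=\operatorname{Re}\int_s^t\langle\hat LW,\zeta_\eta^2\bar W\rangle+\int_s^t\!\!\int\zeta_\eta\,\partial_t\zeta_\eta\,|W|^2 .
\]
Since $\alpha\ge1$, we have $|\partial_t\zeta_\eta|\le C\delta^{-\alpha}\fch_{\{\delta\le2\eta\}}$, and the last term tends to $0$ with $\eta$. Also $\int|\zeta_\eta(x)-\zeta_\eta(y)|^2|x-y|^{-d-\alpha}dy\le C\delta(x)^{-\alpha}$. By Hardy's inequality, $\zeta_\eta^2W$ is therefore bounded in $L^2(s,s';H^{\alpha/2})$, and it converges weakly to $W$. Now (\ref{garding}) and Gronwall's lemma give $W=0$.
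\end{proof}

\section{Obstacle problem and analyticity of the boundary}
\label{sec5}

Fix $t_1\in\II$ and a small $\varsigma\le\rho_0^\alpha$. Let $\YY$ be the Banach space, with the supremum norm, of tuples $Y=(Y_1,\dots,Y_n)$ of bounded continuous maps
\[
Y_j=(Y_j^0,Y_j'):(t_1,t_1+\varsigma]\times\BR^d\to\BC\times\BC^d
\]
such that $Y_j$ is constant along $\ee_j$ and $Y_j'\cdot\ee_j=0$. For small real $\mu=(\mu^0,\mu')\in\BR^{1+d}$, the formula
\begin{equation}
\label{Ymu}
Y_j^\mu(z)=\nabla h_j(z+(t-t_1)\mu)-\nabla h_j(z)
\end{equation}
defines an element of $\YY$. We will show that $Y^\mu$ is the fixed point of a contraction that depends holomorphically on $\mu$.

\subsection{The deformed problem}

The next definitions imitate, for arbitrary complex $(\mu,Y)$, a change of variables that maps $\CC$ onto its translate. They do not require $Y_j$ to be a gradient. Fix $\varrho\in C_c^\infty(\BR^d)$ with integral $1$, and put
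\begin{gather*}
\dot\varphi_j=-Y_j^0-\mu\cdot(\nabla h_j+Y_j),\\
\varphi_j(t,x)=\int\varrho(y)\Big(\int_{t_1}^t\dot\varphi_j(s,x+y)\,ds+\int_0^1y\cdot Y_j'(t,x+\vartheta y)\,d\vartheta\Big)dy,\\
\Theta(z)=z+(t-t_1)\mu+\sum_j\chi_j\varphi_j\ee_j,\\
q_j=\varphi_j\nabla_x\chi_j-\chi_jY_j',\qquad J=1+\sum_j\varphi_j\,\partial_{\ee_j}\chi_j .
\end{gather*}

Suppose first that $(d,n)\neq(1,1)$. By (H4), $L$ is the sum of a principal value integral and a drift $\gamma_0\cdot\nabla_x$. Put
\begin{gather*}
\tilde\gamma=(1+\mu^0)\gamma_0+\mu',\qquad\beta_j=(\chi_j\dot\varphi_j-q_j\cdot\tilde\gamma)/J,\\
\tilde k(x,y)=J(t,y)\,k\Big(y-x+\sum_j\ee_j\int_0^1(y-x)\cdot q_j(t,x+\vartheta(y-x))\,d\vartheta\Big),
\end{gather*}
and define the operator $\LL=\LL(t)$ by
\begin{align}
\label{form}
\langle\LL\phi,\zeta\rangle&=\Big\langle\tilde\gamma\cdot\nabla_x\phi+\sum_j\beta_j\partial_{\ee_j}\phi,\zeta\Big\rangle\\
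&\quad+\frac{1+\mu^0}2\iint(\phi(y)-\phi(x))\big(\zeta(x)\tilde k(x,y)-\zeta(y)\tilde k(y,x)\big)\,dx\,dy.\nonumber
\end{align}
If $d=n=1$, then $q_1=0$ and $J=1$, and we put $\LL=(1+\mu^0)L+\mu'\partial_x+\dot\varphi_1\partial_{\ee_1}$.

The functions $H_i$ and $f_i$ are entire, so in both cases we may define
\[
\tilde H_i=H_i\circ\Theta,\qquad\tilde F=\sum_i\Big((1+\mu^0)\chi_i\,(\nabla f_i)\circ\Theta+\LL(\chi_i\tilde H_i)-\chi_i\LL\tilde H_i\Big).
\]
For $(\mu,Y)=0$ we have $\LL=L$, and $\tilde F$ is the source of $g$.

\begin{lemma}
\label{pert}
There is $\eta_0>0$ such that $\LL$ and $\tilde F$ depend holomorphically on $(\mu,Y)$ for $|\mu|,\|Y\|<\eta_0$. If $|\mu|,\|Y\|<\eta\le\eta_0$, then for all $z_0\in\bigcup_j\Gamma_j$, $\rho\le1$ and $t\in(t_1,t_1+\varsigma]$,
\begin{equation}
\label{small}
\|(\LL-L)\phi\|_{\rho,-}\le C\eta\|\phi\|_{\rho,+},\qquad\|\tilde F\|_{\rho,-}\le C\rho^{\alpha/2}.
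\end{equation}
The constants do not depend on $t_1$ or $\varsigma$.
\end{lemma}

\begin{proof}
Let $\upsilon=(2+\alpha)/4\in(\alpha/2,1)$. The function $x\mapsto\int\varrho(y)\,y\cdot Y_j'(t,x+\vartheta y)\,dy$ is bounded by $C\eta$ and has Lipschitz constant at most $C\eta/\vartheta$. Its $C^\upsilon$ norm is thus at most $C\eta\vartheta^{-\upsilon}$, which is integrable in $\vartheta$. Hence $\varphi_j$ and $J-1$ are $O(\eta)$ in $C^\upsilon(\BR^d)$, and $|q_j|\le C\eta$. The argument of $k$ in $\tilde k(x,y)$ changes sign when $x$ and $y$ are interchanged. So for small $\eta_0$, (H4) gives
\[
|\tilde k(x,y)|\le C\bar k(y-x),\qquad|\tilde k(x,y)-\tilde k(y,x)|\le C|x-y|^{\upsilon-d-\alpha},
\]
the latter for $|x-y|\le1$.

Write $\phi_1=\omega_\rho\phi$ and $\zeta_1=\zeta/\omega_\rho$. We claim that
\begin{equation}
\label{bdd}
|\langle\LL\phi,\zeta\rangle|\le C|\phi_1|_{\rho,+}|\zeta_1|_{\rho,+}.
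\end{equation}
The part of the double integral in (\ref{form}) where $|x-y|>\rho$ is bounded by means of (\ref{long}). For $|x-y|\le\rho$, the integrand is at most $C\,\mathrm D\phi_1\,\mathrm D\zeta_1\,|x-y|^{-d-\alpha}$, where
\[
\mathrm D\phi_1(x,y)=|\phi_1(y)-\phi_1(x)|+|\phi_1(x)|\,(|x-y|/\rho)^\upsilon .
\]
As $2\upsilon>\alpha$, the Cauchy--Schwarz inequality gives the required bound.

Each first order term has the form $\beta\,\partial_{\ee}$ with a fixed vector $\ee$ and a coefficient $\beta$ that is bounded and Lipschitz along $\ee$. On each line parallel to $\ee$, such an operator is bounded from $H^{1/2}$ to $H^{-1/2}$. We integrate over these lines and use $\alpha\ge1$. Differentiating the weight adds at most $C\rho^{-1}\|\phi_1\|_{L^2}\|\zeta_1\|_{L^2}$, and $\rho^{-1}\le\rho^{-\alpha}$. This proves (\ref{bdd}). For $d=n=1$, use Proposition \ref{var} instead of the estimate of the double integral.

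By dominated convergence, $\langle\LL\phi,\zeta\rangle$ is holomorphic in $(\mu,Y)$. A bounded, weakly holomorphic map is holomorphic, and the Schwarz lemma turns (\ref{bdd}) into the first estimate in (\ref{small}).

The $C^\upsilon$ norm of $\tilde H_i$ on $\BB(x,1)$ is at most $CN(x)$. Hence $\|\tilde H_i\|_{1,+}\le C$, so $\tilde F$ is holomorphic and $\|\tilde F\|_{1,-}\le C$. Each $\chi_i$ is constant on $\BB(x_0,4\rho_0)$. So on $\BB(x_0,2\rho_0)$,
\[
\LL(\chi_i\tilde H_i)-\chi_i\LL\tilde H_i=(1+\mu^0)\int(\chi_i(y)-\chi_i(x_0))\,\tilde H_i(y)\,\tilde k(\cdot,y)\,dy,
\]
and $\tilde F$ is a bounded function on that ball. (For $n=1$ the left-hand side is zero.)

Take a smooth cutoff $\zeta$ supported in $\BB(x_0,2\rho_0)$ and equal to $1$ on $\BB(x_0,\rho_0)$. Then $\|\zeta\tilde F\|_{\rho,-}\le C\rho^{\alpha/2}$. The function $(1-\zeta)\omega_\rho/\omega_1$ and its gradient are $O(\rho^{\alpha_2})$, so $\|(1-\zeta)\tilde F\|_{\rho,-}\le C\rho^{\alpha_2}\le C\rho^{\alpha/2}$.
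\end{proof}

By Proposition \ref{var} with $\rho=1$, (\ref{small}) and a Neumann series, for small $\eta$ there is a unique variational solution $\tilde g$ on $(t_1,t_1+\varsigma)$ with data $g(t_1)$ and source $(\LL-L)\tilde g+\tilde F$. In other words,
\begin{equation}
\label{deformed}
\partial_t\tilde g=\LL\tilde g+\tilde F\ \text{ in }\CC,\qquad\tilde g=0\ \text{ outside }\CC,\qquad\tilde g(t_1)=g(t_1).
\end{equation}
For each $t$, $\tilde g(t)\in\HH$ depends holomorphically on $(\mu,Y)$. For $(\mu,Y)=0$ we have $\tilde g=g$.

\begin{lemma}
\label{real}
Let $\mu$ be real and $Y=Y^\mu$, with $|\mu|,\|Y\|<\eta$ and $\eta$ small. Then $\tilde g=(\nabla U)\circ\Theta-\sum_i\chi_i\tilde H_i$. In particular, $\tilde g=(\nabla v_j)\circ\Theta$ near $\Gamma_j$.
\end{lemma}

\begin{proof}
The function $h_j(z)-h_j(z+(t-t_1)\mu)$ vanishes at time $t_1$, has time derivative $\dot\varphi_j$ and has spatial gradient $-Y_j'$. So it equals $\varphi_j$, and $q_j=\nabla_x(\chi_j\varphi_j)$. Thus $\Theta$ is a $C^1$ diffeomorphism close to the identity, with spatial differential $I+\sum_j\ee_j\otimes q_j$ and spatial Jacobian $J$. Where $\chi_j=1$ we have $h_j\circ\Theta=h_j$. Hence $\Theta$ preserves each $\EE_j$ and $\CC$.

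Moreover, $\tilde k(x,y)=J(t,y)\,k(\Theta(t,y)-\Theta(t,x))$. For smooth $\Phi$ with derivatives bounded by $CN$, change variables in the truncated principal value integral and symmetrize in $(x,y)$. With the chain rule, this gives
\begin{equation}
\label{chain}
(\partial_t-\LL)(\Phi\circ\Theta)=(1+\mu^0)\big((\partial_t-L)\Phi\big)\circ\Theta
\end{equation}
in the weak sense.

By Proposition \ref{var} applied to $g$, the function $\nabla U$ is square integrable in time with values in $\HH^+$, and $(\partial_t-L)\nabla U=0$ in $\CC$. Apply (\ref{chain}) to mollifications of $\nabla U$ and pass to the limit using (\ref{bdd}). We find that $(\partial_t-\LL)((\nabla U)\circ\Theta)=0$ in $\CC$. Applied to $H_i$, (\ref{chain}) gives $(\partial_t-\LL)\tilde H_i=-(1+\mu^0)(\nabla f_i)\circ\Theta$.

Hence $(\nabla U)\circ\Theta-\sum_i\chi_i\tilde H_i$ satisfies the equation in (\ref{deformed}). It is continuous, vanishes on $\EE$, and equals $g$ at time $t_1$. The assertion follows by uniqueness.
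\end{proof}

\subsection{The fixed point equation}

For complex parameters $\tilde g$ has no sign, and we have only $L^2$ estimates for it. We therefore define the boundary value of the quotient of its components through averages. Let $z_0\in\Gamma_j$ with $t_0\in(t_1,t_1+\varsigma]$, and use the notation of Section \ref{sec4}. For $\kappa\le1/16$ and $l\ge0$ put
\[
R_l=\kappa^l(t_0-t_1)^{1/\alpha},\qquad s_l=t_0-R_l^\alpha,\qquad\tilde p=\tilde g\cdot\ee,\qquad\nn_l=\frac{\int_{D_{R_l}}\tilde g(s_l,x)\,dx}{\int_{D_{R_l}}\tilde p(s_l,x)\,dx}.
\]

\begin{proposition}
\label{ratio}
There are $\kappa,\eta,C_2>0$ such that the following holds for all small $\varsigma$ and all $|\mu|,\|Y\|<\eta$. The vectors $\nn_l$ are well defined, they converge to a limit $\nn_\infty$ uniformly in $(z_0,\mu,Y)$, and
\[
|\nn_\infty-\nabla h_j(z_0)|\le C_2\,\varsigma^{\eps/\alpha}.
\]
\end{proposition}

\begin{proof}
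Put
\[
p_l=p(s_l),\qquad|\phi|_l=\frac{\|\phi\|_{R_l}}{\pi(R_l)},\qquad\Pi_l\phi=\frac{\int_{D_{R_l}}\phi}{\int_{D_{R_l}}p_l}.
\]
Then $\Pi_lp_l=1$. By (\ref{gp}) and (\ref{carleson}), $|p_l|_l\le C$ and $|\Pi_l\phi|\le C|\phi|_l$. Let $\lambda_l$ be the functional of Proposition \ref{step} for $\rho=R_l$, so that $|\lambda_l(\phi)|\le C|\phi|_l$.

We choose in turn a small number $\theta$, then $\kappa$, then $\eta$ and finally $\varsigma$. Constants denoted by $C$ or implied by $O(\cdot)$ do not depend on these choices, while $C_\kappa$ may depend on $\kappa$.

\emph{Step 1: passing from one scale to the next.} Let $\Phi$ be a linear combination of the components of $\tilde g$, with coefficients bounded by $C$. On $[s_l,s_{l+1}]$ write $\Phi=\Phi^0+\Phi^1$, where $\Phi^0$ is the variational solution with data $\Phi(s_l)$ and source $0$. By (\ref{energy}) and (\ref{small}) with $\rho=R_l$,
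\[
\|\Phi^1(s_{l+1})\|_{R_l}\le C\big(\eta\|\Phi(s_l)\|_{R_l}+R_l^\alpha\big).
\]
By (\ref{gr}), $|\cdot|_{l+1}\le C_\kappa|\cdot|_l$ and $R_l^\alpha/\pi(R_l)\le CR_l^\eps$. Apply Proposition \ref{step} to $\Phi^0$. Choose $\kappa$ so that $C\kappa^\eps\le\theta/2$ and $\kappa^\eps\le\theta$, and then $\eta$ so that $C_\kappa\eta\le\theta/2$. We obtain
\begin{equation}
\label{star}
\Phi(s_{l+1})=\lambda_l(\Phi(s_l))\,p_{l+1}+\mathsf E,\qquad|\mathsf E|_{l+1}\le\theta|\Phi(s_l)|_l+\eps_0\theta^l,
\end{equation}
where $\eps_0=C_\kappa\varsigma^{\eps/\alpha}$. We take $\varsigma$ so small that $\eps_0\le\theta$.

By (\ref{gp}), $|g(s_l)\cdot\ee-p_l|_l\le C\eps_0$. Using (\ref{star}) for $(\mu,Y)=0$ and $\Phi=g\cdot\ee$, and applying $\Pi_{l+1}$, we get
\begin{equation}
\label{lam}
\lambda_l(p_l)=1+O(\theta).
\end{equation}

\emph{Step 2: the denominator.} Let $a_l=\Pi_l\tilde p(s_l)$. We claim that
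\begin{equation}
\label{den}
|a_l|\ge2^{-l-1},\qquad\tilde p(s_l)=a_l(p_l+\phi_l),\qquad|\phi_l|_l\le\sqrt\theta .
\end{equation}
For $l=0$ this follows from (\ref{gp}), since $s_0=t_1$. If it holds for $l$, then $\eps_0\theta^l\le2\theta|a_l|$. So by (\ref{star}) and (\ref{lam}),
\[
\tilde p(s_{l+1})=a_l\big((1+O(\sqrt\theta))\,p_{l+1}+\mathsf E'\big),\qquad|\mathsf E'|_{l+1}\le C\theta .
\]
Thus $a_{l+1}=a_l(1+O(\sqrt\theta))$ and $|\phi_{l+1}|_{l+1}\le C\theta$. For small $\theta$ this proves (\ref{den}). In particular, $\nn_l=\Pi_l\tilde g(s_l)/a_l$ is well defined.

\emph{Step 3: the quotient.} Let $W_l=\tilde g(s_l)-\nn_l\tilde p(s_l)$. By (\ref{gp}), $|W_0|_0+|\nn_0-\nabla h(z_0)|\le C\eps_0$. As long as $|\nn_l-\nabla h(z_0)|\le1$, we may apply (\ref{star}) to the components of $\Phi=\tilde g-\nn_l\tilde p$. With $\lambda=\lambda_l(W_l)$, this gives
\begin{align*}
a_{l+1}(\nn_{l+1}-\nn_l)&=\lambda+\Pi_{l+1}\mathsf E,\\
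W_{l+1}&=\mathsf E-(\Pi_{l+1}\mathsf E)(p_{l+1}+\phi_{l+1})-\lambda\phi_{l+1}.
\end{align*}
Hence, by (\ref{den}),
\begin{align*}
|W_{l+1}|_{l+1}&\le C\sqrt\theta\,|W_l|_l+C\eps_0\theta^l,\\
|\nn_{l+1}-\nn_l|&\le C2^l\big(|W_l|_l+\eps_0\theta^l\big).
\end{align*}
Fix $\theta\le1/4$ with $C\sqrt\theta\le1/8$. By induction, $|W_l|_l\le C\eps_04^{-l}$ and $|\nn_{l+1}-\nn_l|\le C\eps_02^{-l}$. For small $\varsigma$ the restriction on $\nn_l$ is therefore never violated, and the proposition follows.
\end{proof}

\begin{theorem}
\label{main}
Let $1\le\alpha<2$, and assume {\rm(P)} and {\rm(H1)--(H4)}. Then $u\in C^1((0,\infty)\times\BR^d)$, the exercise region is the disjoint union of the sets \mbox{\rm(\ref{graph})}, and each $b_j$ is real analytic on $(0,\infty)\times\ee_j^\perp$. More precisely, for every compact $\II\subset(0,\infty)$ there is $C$ such that all partial derivatives of $b_j$ of order $l\ge1$ are bounded by $C^l\,l!$ on $\II\times\ee_j^\perp$.
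\end{theorem}

\begin{proof}
In view of Section \ref{sec3}, only the assertions on $b_j$ remain to be proved. For $|\mu|,\|Y\|<\eta$ and $z\in(t_1,t_1+\varsigma]\times\BR^d$, let $z_0=z-h_j(z)\ee_j\in\Gamma_j$ and define
\[
\TT(\mu,Y)_j(z)=\nn_\infty-\nabla h_j(z_0).
\]
Each $\nn_l$ is continuous in $z_0$, because $\tilde g$ is weakly continuous in time. It is holomorphic in $(\mu,Y)$, and $\nn_l\cdot\ee_j=1$. So by Proposition \ref{ratio}, $\TT$ takes values in $\YY$ and is bounded and pointwise holomorphic. Hence it is holomorphic.

Choose $\varsigma$ so small that $\|\TT\|\le\eta/8$. By Cauchy's estimate, $\TT(\mu,\cdot)$ is a contraction of the ball $\{\|Y\|\le\eta/2\}$ with constant $1/4$. Its unique fixed point $Y(\mu)$ in this ball is a uniform limit of iterates, and so it is holomorphic for $|\mu|<\eta$.

Now let $\mu$ be real, $|\mu|<\eta$. By Corollary \ref{stefan}, after decreasing $\varsigma$ we have $\|Y^\mu\|\le\eta/2$. Take $Y=Y^\mu$. By Lemma \ref{real}, $\nn_l$ is an average of $\nabla v_j/p_j$, with positive weights, over the set $\Theta(\{s_l\}\times D_{R_l})$. These sets lie in cylinders $Q_R(\Theta(z_0))$ with $R\to0$, and $\Theta(z_0)\in\Gamma_j$. So by (\ref{st}),
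\[
\nn_\infty=\nabla h_j(\Theta(z_0))=\nabla h_j(z_0+(t_0-t_1)\mu).
\]
This says that $\TT(\mu,Y^\mu)=Y^\mu$, and therefore $Y^\mu=Y(\mu)$.

Taking $z=(t_1+\varsigma,x)$ in (\ref{Ymu}), we get
\[
\nabla h_j(z+\varsigma\mu)=\nabla h_j(z)+Y(\mu)_j(z),\qquad\mu\in\BR^{1+d},\ |\mu|<\eta .
\]
The right-hand side is holomorphic and bounded on the complex ball $|\mu|<\eta$. Neither the bound nor $\eta$ and $\varsigma$ depend on $t_1\in\II$ or on $x$. Since $\II$ is arbitrary, Cauchy's estimates complete the proof.
\end{proof}

\section{Examples and the finite variation case}
\label{sec6}

\begin{example}
The following payoffs satisfy (P). All strikes are positive.
\begin{enumerate}
\item \underline{Index and spread options (put)}: $\psi=(K-\sum_{i=1}^dw_iS^i)^+$. Here all $w_i\ne0$, some $w_i>0$, $r>0$, and $\delta_i>0$ whenever $w_i<0$.
\item \underline{Index and spread options (call)}: $\psi=(\sum_{i=1}^dw_iS^i-K)^+$. Here all $w_i\neq0$, some $w_i>0$, and $\delta_i>0$ whenever $w_i>0$.
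\item \underline{Max options (call) and multiple strike options}: $\psi=(\max_i(S^i-K_i))^+$, with all $\delta_i>0$. Here $n=d$, $I_j=\{j\}$ and $\ee_j=-e_j$. By Theorem \ref{main}, the critical price of each asset is an analytic function of the time to maturity and of the prices of the other assets.
\end{enumerate}
\end{example}

\begin{example}
Let $\xi$ be, up to a linear drift, a Brownian motion with mean vector $a$ and nonsingular covariance $\Sigma$, time-changed by an independent driftless subordinator. Suppose that the L\'evy measure $\mathsf m$ of the subordinator has, near $0$, a density comparable to $s^{-1-\alpha/2}$. Suppose also that $Ee^{\lambda\cdot\xi_1}<\infty$ for $\lambda$ in a neighbourhood of $\{0,e_1,\dots,e_d\}$. Then
\[
k(y)=e^{a\cdot\Sigma^{-1}y}\,k_0(y\cdot\Sigma^{-1}y),\qquad k_0(q)=c\int_0^\infty s^{-d/2}e^{-q/(2s)-s\,a\cdot\Sigma^{-1}a/2}\,\mathsf m(ds).
\]
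The function $k_0$ is positive and decreasing, and it is comparable to $q^{-(d+\alpha)/2}$ near $0$. By monotonicity and the moment assumption, $k(y)\le Ce^{-y^\vee-c|y|}$ for $|y|\ge1$.

Moreover, $k_0$ is holomorphic for $\operatorname{Re}q>0$, with $|k_0(q)|\le k_0(\operatorname{Re}q)$. Hence $|k(y+\zeta)|\le e^{Cc_0|y|}k((1-Cc_0)y)$ for $|\zeta|<c_0|y|$. Finally, $k(-y)=e^{-2a\cdot\Sigma^{-1}y}k(y)$. So (H1)--(H4) hold with a small $c_0$.

This covers the normal inverse Gaussian model ($\alpha=1$) and the normal tempered stable models with $1\le\alpha<2$, in any dimension and with arbitrary nondegenerate correlations.
\end{example}

We close by showing that the range of $\alpha$ in Theorem \ref{main} cannot be enlarged.

\begin{proposition}
\label{sharp}
For every $\alpha\in(0,1)$ there is a model with $d=1$, satisfying {\rm(H1)} and {\rm(H2)}, in which the exercise boundary of the put $\psi=(1-e^x)^+$ is not real analytic on $(0,\infty)$. Here {\rm(P)} holds, and {\rm(H3)} and {\rm(H4)} impose no condition.
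\end{proposition}

\begin{proof}
Let $k_1(y)=y^{-1-\alpha}e^{-2y}\fch_{\{y>0\}}$, $\delta_1=0$ and $0<r<\int(e^y-1)k_1(y)\,dy$. Then $\xi$ is the sum of a driftless subordinator and a negative drift $-c_1t$. Let $\theta_1>0$ solve $Ee^{-\theta_1\xi_1}=e^r$. As there are no negative jumps, the perpetual put is exercised at the level $b^{(1)}_\infty=\log(\theta_1/(1+\theta_1))$ (Mordecki (2002)). The finite maturity boundary $b^{(1)}(t)$ decreases to $b^{(1)}_\infty$ as $t\to\infty$.

Put $\underline b=b^{(1)}_\infty-1$ and fix $a>c_1-\underline b$. Choose $\varkappa\in C_c^\infty(a,\infty)$ such that
\[
\int\varkappa(y)\,dy=\int e^y\varkappa(y)\,dy=0,\qquad\int e^{-\theta_1y}\varkappa(y)\,dy\ne0 .
\]
Let $k_2=k_1+\eta\varkappa$ with small $\eta>0$. The two models have the same drift, the same jumps of size at most $a$, and the same rate of larger jumps. Their perpetual levels are different, and both exceed $\underline b$.

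Let $t\le1$ and $x>\underline b$. In either model the supremum in (\ref{value}) may be restricted to stopping times not exceeding the first passage below $\underline b$. If a jump larger than $a$ occurs before such a time, then $X$ stays above $\underline b+a-c_1>0$ until maturity, and the payoff is zero. So $u(t,x)$ is the value of a stopping problem for the process killed at its first jump larger than $a$. This killed process has the same law in both models.

Hence $b^{(1)}=b^{(2)}$ on $(0,1]$, while the two functions have different limits at infinity. They cannot both be analytic on $(0,\infty)$.
\end{proof}

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Abatangelo, N., and X. Ros-Oton (2020): Obstacle problems for integro-differential operators: higher regularity of free boundaries, \emph{Adv. Math.} 360, 106931.
\item Angenent, S. (1990): Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115, 91--107.
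\item Athanasopoulos, I., and L. Caffarelli (1985): A theorem of real analysis and its application to free boundary problems, \emph{Comm. Pure Appl. Math.} 38, 499--502.
\item Barrios, B., A. Figalli, and X. Ros-Oton (2018): Free boundary regularity in the parabolic fractional obstacle problem, \emph{Comm. Pure Appl. Math.} 71, 2129--2159.
\item Bayraktar, E., and H. Xing (2009): Analysis of the optimal exercise boundary of American options for jump diffusions, \emph{SIAM J. Math. Anal.} 41, 825--860.
\item Bogdan, K., T. Kulczycki, and M. Kwa\'snicki (2008): Estimates and structure of $\alpha$-harmonic functions, \emph{Probab. Theory Related Fields} 140, 345--381.
\item Broadie, M., and J. Detemple (1997): The valuation of American options on multiple assets, \emph{Math. Finance} 7, 241--286.
\item Caffarelli, L., and A. Figalli (2013): Regularity of solutions to the parabolic fractional obstacle problem, \emph{J. Reine Angew. Math.} 680, 191--233.
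\item De Angelis, T., and G. Peskir (2020): Global $C^1$ regularity of the value function in optimal stopping problems, \emph{Ann. Appl. Probab.} 30, 1007--1031.
\item De Angelis, T., and G. Stabile (2019): On Lipschitz continuous optimal stopping boundaries, \emph{SIAM J. Control Optim.} 57, 402--436.
\item De Silva, D., and O. Savin (2015): A note on higher regularity boundary Harnack inequality, \emph{Discrete Contin. Dyn. Syst.} 35, 6155--6163.
\item Escher, J., J. Pr\"uss, and G. Simonett (2003): Analytic solutions for a Stefan problem with Gibbs--Thomson correction, \emph{J. Reine Angew. Math.} 563, 1--52.
\item Figalli, A., X. Ros-Oton, and J. Serra (2023): Regularity theory for nonlocal obstacle problems with critical and subcritical scaling, arXiv:2306.16008.
\item Klimsiak, T., and A. Rozkosz (2018): The valuation of American options in a multidimensional exponential L\'evy model, \emph{Math. Finance} 28, 1107--1142; arXiv:1602.08887.
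\item Koch, H., A. R\"uland, and W. Shi (2019): Higher regularity for the fractional thin obstacle problem, \emph{New York J. Math.} 25, 745--838.
\item Kukuljan, T. (2022): $C^{2,\alpha}$ regularity of free boundaries in parabolic non-local obstacle problems, arXiv:2203.04055.
\item Lamberton, D., and M. Mikou (2008): The critical price for the American put in an exponential L\'evy model, \emph{Finance Stoch.} 12, 561--581.
\item Lamberton, D., and M. Mikou (2012): The smooth-fit property in an exponential L\'evy model, \emph{J. Appl. Probab.} 49, 137--149.
\item Laurence, P., and S. Salsa (2009): Regularity of the free boundary of an American option on several assets, \emph{Comm. Pure Appl. Math.} 62, 969--994.
\item Lions, J.-L., and E. Magenes (1972): \emph{Non-Homogeneous Boundary Value Problems and Applications}, Vol.~I, Springer.
\item Mordecki, E. (2002): Optimal stopping and perpetual options for L\'evy processes, \emph{Finance Stoch.} 6, 473--493.
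\item Peskir, G., and A. Shiryaev (2006): \emph{Optimal Stopping and Free-Boundary Problems}, Birkh\"auser.
\item Ruelle, D. (1979): Analycity properties of the characteristic exponents of random matrix products, \emph{Adv. Math.} 32, 68--80.
\item Villeneuve, S. (1999): Exercise regions of American options on several assets, \emph{Finance Stoch.} 3, 295--322.
\item Yang, C., L. Jiang, and B. Bian (2006): Free boundary and American options in a jump-diffusion model, \emph{European J. Appl. Math.} 17, 95--127.
\item Zhang, C. (2023): On higher order boundary Harnack and analyticity of free boundaries, arXiv:2303.04182.
\end{list}

\end{document}
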